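\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BR{\mathbb R}
\def\BN{\mathbb N}
\def\BH{\mathbb H}
\def\BF{\mathbb F}
\def\cG{\mathcal G}
\def\cD{\mathcal D}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\def\cK{\mathcal K}
\def\ve{\varepsilon}
\def\ot{\otimes}
\def\detp{{\det}'}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

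\title[Torsion growth in arbitrary dimension]{Growth of homology torsion in finite coverings of hyperbolic manifolds of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the torsion Singer conjecture along cofinal towers of finite coverings of a closed hyperbolic $n$-manifold with virtually RFRS fundamental group: the torsion of $H_j$ grows subexponentially unless $n=2j+1$. In the remaining degree we bound the growth rate by the $L^2$-torsion.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Growth of homology torsion in each degree}
Suppose $M$ is a closed oriented hyperbolic manifold of dimension $n\ge 2$, with fundamental group $\Pi$. Let $\cG$ denote the set of finite index subgroups of $\Pi$. Each $\Gamma\in\cG$ determines a finite covering $M_\Gamma$, and we write $t_j(\Gamma)$ for the order of the torsion subgroup of $H_j(M_\Gamma,\BZ)$.

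When $n=3$ only $t_1$ can differ from $1$, and L\^e \cite{Le} proved that its exponential growth rate is at most $\vol(M)/6\pi$. In higher dimensions the torsion may be spread over many degrees. The conjectures of Bergeron--Venkatesh \cite{BV} and L\"uck \cite{Luck:GAFA} predict that it grows exponentially only in degree $(n-1)/2$, and there at the rate given by the $L^2$-torsion. The first half of this prediction is known as the \emph{torsion Singer conjecture}, see \cite[Chapter 6]{Kam}. The difficulty is that the known link with geometry, through Reidemeister torsion, sees only an alternating sum of the numbers $\ln t_j$.

We prove the first half, and the upper bound in the second half, for all sufficiently deep coverings. All limits are taken over the directed set $\cG$. Thus $\lim_\Gamma f(\Gamma)=c$ means that for every $\ve>0$ there is $\Gamma_0\in\cG$ such that $|f(\Gamma)-c|<\ve$ for all $\Gamma\in\cG$ contained in $\Gamma_0$. Equivalently, $f(\Gamma_i)\to c$ for every \emph{cofinal} sequence, that is, every sequence such that each member of $\cG$ contains almost all $\Gamma_i$. For example, $\Gamma_i$ may be the intersection of all subgroups of index at most $i$.

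\begin{thm}\label{thm.1}
Suppose $M$ is a closed oriented hyperbolic $n$-manifold and $\Pi$ is virtually RFRS.

(a) If $n\neq 2j+1$, then $\displaystyle\lim_\Gamma\frac{\ln t_j(\Gamma)}{[\Pi:\Gamma]}=0$.

(b) If $n=2m+1$, then $\displaystyle\limsup_\Gamma\frac{\ln t_m(\Gamma)}{[\Pi:\Gamma]}\le c_n\vol(M)$.
\end{thm}

Here $c_n>0$ is the constant for which the $L^2$-torsion of $M$ equals $(-1)^mc_n\vol(M)$. For instance $c_3=1/6\pi$ and $c_5=31/45\pi^2$, see \cite[Theorem 3.152]{Luck:book}. Agol's RFRS condition is recalled in Section \ref{sec:rfrs}. It holds virtually for every virtually special group \cite{Agol,HW1}, in particular for cocompact arithmetic lattices of simplest type \cite{BHW,HW2}. In even dimensions all arithmetic lattices are of this type.

\begin{corollary}
For every closed oriented arithmetic hyperbolic manifold of even dimension, homology torsion grows subexponentially in all degrees along every cofinal sequence of finite coverings.
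\end{corollary}

\subsection{Twisted coefficients}
Let $W$ be a $\BZ[\Pi]$-module which is free of finite rank over $\BZ$, and let $t_j(\Gamma;W)$ be the order of the torsion subgroup of $H_j(\Gamma;W)$. Fix a triangulation of $M$ and a basis of $W$. With the diagonal action, $E=C_*(\tilde M)\ot W$ is a based complex of free $\BZ[\Pi]$-modules, and $E_\Gamma=\BZ\ot_{\BZ[\Gamma]}E$ computes $H_*(\Gamma;W)$. We write $\partial_j$ and $\partial_{j,\Gamma}$ for the differentials of $E$ and $E_\Gamma$, and put
$$\rho^{(2)}(M;W)=\sum_{j=1}^n(-1)^{j+1}\ln{\det}_\Pi(\partial_j),$$
where $\det_\Pi$ is the Fuglede--Kadison determinant. The geometric determinant $\detp$ and the regulator $\reg_j$ are defined in Section \ref{sec:lattice}. Theorem \ref{thm.1} is the case $W=\BZ$ of the first two parts of the following result.

\begin{thm}\label{thm.2}
Suppose $M$ is as in Theorem \ref{thm.1} and $W$ is as above.

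(a) If $n\ne 2j+1$, then $\lim_\Gamma \ln t_j(\Gamma;W)/[\Pi:\Gamma]=0$.

(b) If $n=2m+1$, then $\limsup_\Gamma\ln t_m(\Gamma;W)/[\Pi:\Gamma]\le(-1)^m\rho^{(2)}(M;W)$.

(c) If $2j\neq n+1$, then $\lim_\Gamma\ln\detp(\partial_{j,\Gamma})/[\Pi:\Gamma]=\ln\det_\Pi(\partial_j)$.

(d) If $|2j-n|>1$, then $\lim_\Gamma\ln\reg_j(E_\Gamma)/[\Pi:\Gamma]=0$.
\end{thm}

Suppose now that $M$ is arithmetic of simplest type and $n=2m+1$. An arithmetic module $W$ is \emph{strongly acyclic} if the Laplacians on $W\ot\mathbb C$-valued forms on all the $M_\Gamma$ have a common spectral gap at $0$. Bergeron and Venkatesh construct such modules, and prove for them that
$$\frac1{[\Pi:\Gamma]}\sum_j(-1)^{j+m}\ln t_j(\Gamma;W)\longrightarrow c_W\vol(M)$$
as the injectivity radius of $M_\Gamma$ tends to infinity, with an explicit $c_W>0$. See \cite[(1.4.2) and Theorem 4.5]{BV}; the proof does not use that $\Gamma$ is a congruence subgroup. By Theorem \ref{thm.2}(a), only one term of the sum contributes. This determines the growth rate in every degree.

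\begin{corollary}
For such $M$ and strongly acyclic $W$, the limit $\lim_\Gamma\ln t_j(\Gamma;W)/[\Pi:\Gamma]$ equals $c_W\vol(M)$ if $j=m$, and $0$ otherwise.
\end{corollary}

\subsection{Infinite cyclic coverings}
The $L^2$-Betti numbers $b_j^{(2)}(\Pi)$ vanish for $2j\neq n$, by Dodziuk \cite{Dod}. Our proof rests on a second vanishing theorem, which needs no assumption on $\Pi$.

\begin{thm}\label{thm.3}
Suppose $M$ is any closed oriented hyperbolic $n$-manifold and $\varphi:\Pi\to\BZ$ is an epimorphism. Then $b_j^{(2)}(\ker\varphi)=0$ whenever $2j+1<n$.
\end{thm}

In particular, if $M$ fibers over the circle, then the fiber satisfies the Singer conjecture.

Here is why a second vanishing is needed. By Kielak's fibering theorem, the vanishing of $b_j^{(2)}(\Pi)$ allows one to cancel all but a fraction $O(1/L)$ of the cells in a suitable $L$-fold cyclic covering. The remaining boundary maps have entries of size $e^{O(L)}$. The two effects balance, and in dimension 3 they leave room for exponential torsion. Theorem \ref{thm.3} reduces the fraction to $o(1/L)$ while keeping entries of size $e^{O(L)}$.

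\subsection{Growth of Betti numbers}
The cancellation just described takes place over $\BQ$ and introduces denominators. To deal with the finitely many primes dividing them, we use a recent theorem of Chen \cite[Theorem 1.1 and Corollary A.1]{Chen}. It says that if $M$ is as in Theorem \ref{thm.1}, $\BF$ is any field, and $U$ is a finite-dimensional $\BF[\Pi]$-module, then
\begin{equation}\label{eq.Chen}
\lim_\Gamma\frac{\dim_\BF H_j(\Gamma;U)}{[\Pi:\Gamma]}=0\qquad\text{for } 2j\ne n .
\end{equation}
This limits the number of cyclic factors of the torsion at each fixed prime. It gives no control of their orders, or of the set of primes that occur. Theorem \ref{thm.3} and Theorem \ref{thm.2}(c),(d) do not depend on \eqref{eq.Chen}. Neither does Theorem \ref{thm.1} when $n\le5$, see Remark \ref{rem.low}.

\subsection{Related results}
Subexponential torsion growth in a range of degrees was proved for groups such as $SL_d(\BZ)$ by Abert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG}, and in degree one for higher rank lattices by Slutsky \cite{Slutsky}. Okun and Schreve \cite{OS1} computed torsion growth for right-angled Artin groups. Sauer \cite{Sauer} bounded it in every degree by a non-sharp multiple of the volume. As far as we know, subexponential growth in all degrees other than $(n-1)/2$ was not known for any exhaustive tower over a closed hyperbolic manifold of dimension $n\geq4$.

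Our results have two limitations. First, a cofinal sequence is more special than a sequence with trivial intersection, which is what is allowed in \cite{Le,Luck:GAFA}. Congruence towers of the lattices considered here are not cofinal, so the original conjecture of \cite{BV} is not covered. Second, we prove no lower bound in Theorem \ref{thm.1}(b). For counterexamples concerning more general towers, see Guo \cite{Guo} for torsion in cusped 3-manifolds and Kammeyer \cite{Kam2} for determinants.

\subsection{Organization}
In Section \ref{sec:small} we define small contractions and show that they control torsion, determinants and regulators. In Section \ref{sec:construct} we construct them, assuming that the kernels of certain characters have vanishing $L^2$-Betti numbers. In Section \ref{sec:cube} we verify this assumption for one arithmetic lattice in each dimension. Section \ref{sec:proof} transfers the result to all cocompact lattices and completes the proofs. The appendix proves the version of Kielak's theorem that we need.

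\section{Lattices, small contractions, and torsion}\label{sec:small}

\subsection{Volume of lattices}\label{sec:lattice}
We follow \cite[Section 2]{Le}. A \emph{lattice} is a discrete subgroup of a Euclidean space, and its volume is the covolume in its real span. For a linear map $q$, let $\detp q$ be the product of the non-zero singular values. If $q$ is defined on a lattice $\Lambda$ and has discrete image, then
\begin{equation}\label{eq.vol}
\vol(\ker q)\,\vol(\im q)=\detp(q)\,\vol(\Lambda).
\end{equation}
Let $Q:\BZ^a\to\BZ^b$ be an integer matrix. Write $\overline{\im Q}$ for the set of integer vectors in the rational span of $\im Q$, and $t(Q)=[\overline{\im Q}:\im Q]$. Then $t(Q)=t(Q^T)$, and \eqref{eq.vol} gives
\begin{equation}\label{eq.det}
\detp Q=t(Q)\,\vol(\ker Q)\,\vol(\overline{\im Q}).
\end{equation}
Sublattices of $\BZ^a$ have volume at least $1$. So each factor on the right lies between $1$ and $\detp Q$. We also use that $\vol(\ker Q)=\vol(\overline{\im Q^T})$, as these lattices are orthogonal complements in $\BZ^a$.

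\begin{lemma}\label{r.lattice}
Suppose a linear map $q$ of norm at most $\beta$ sends $\ker Q\subset\BZ^a$ onto a finite index subgroup of a lattice $\Lambda$ of rank $b$. Then $\vol(\Lambda)\le\beta^b\detp Q$.
\end{lemma}
\begin{proof}
Apply \eqref{eq.vol} to the restriction of $q$ to $\ker Q$. Its kernel has volume at least $1$, so $\vol(\Lambda)\le\vol(q(\ker Q))\le\beta^b\vol(\ker Q)$.
\end{proof}

Consider a complex of based free abelian groups of finite rank. The torsion of its $j$-th homology has order $t(\partial_{j+1})$. The orthogonal projections of the integral $j$-cycles and of the integral $j$-cocycles to the harmonic $j$-chains are mutually dual lattices. The \emph{regulator} is the volume of the first:
$$\reg_j=\vol(\ker\partial_j)/\vol(\overline{\im\partial_{j+1}}).$$

\subsection{Small contractions}
Let $G$ be a finitely generated residually finite group. Let $C$ be a resolution of $\BZ$ by finitely generated free $\BZ[G]$-modules with chosen bases. The translates $ge$ of the basis elements are called \emph{cells}. The distance between $ge$ and $g'e'$ is the word length of $g^{-1}g'$.

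Suppose $H\le G$ has finite index. An \emph{$H$-operator} is an $H$-equivariant linear map $T:\BQ\ot C_j\to\BQ\ot C_l$, viewed as a matrix indexed by cells. Its \emph{propagation} is the largest distance between a cell $c$ and a cell occurring in $Tc$. Let $|T|$ be the largest $\ell^1$-norm of a row or column of $T$. This norm is submultiplicative, and it bounds the operator norm of the map induced by $T$ on each finite quotient of $C$. The \emph{density} of an $H$-invariant set $\cP$ of cells is $\dens(\cP)=|H\backslash\cP|/[G:H]$.

\begin{definition}\label{def.small}
A \emph{$(k,\ve)$-contraction} of $C$ consists of a finite index subgroup $H$, an $H$-invariant set $\cP$ of cells, a number $D\ge1$, and $H$-operators $S:\BQ\ot C_j\to\BQ\ot C_{j+1}$ for $0\le j\le k$, with the following properties.

(i) $S$ has propagation at most $D$, $|S|\le e^D$, and $NS$ is integral for some positive integer $N\le e^D$.

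(ii) In each degree $j\le k$, the operator $F=1-\partial S-S\partial$ is a sum of at most six terms $UPU'$. Here $P$ is the coordinate projection onto $\cP$, and $U,U'$ are $H$-operators with $U'$ of propagation at most $D$.

(iii) $D\cdot\dens(\cP)\le\ve$.

We say that $C$ \emph{has small contractions through degree $k$} if it has a $(k,\ve)$-contraction for every $\ve>0$.
\end{definition}

Similar trade-offs between the number of cells and the size of boundary maps underlie the cheap rebuildings of \cite{ABFG,LLMSU}. Here denominators are allowed, and the bound on propagation will let us change the lattice.

\subsection{Consequences of small contractions}
Let $W$ be a $\BZ[G]$-module, free over $\BZ$ with basis $w_1,\dots,w_d$. Give $E=C\ot W$ the $\BZ$-basis $ge\ot gw_i$. For $\Gamma\le G$ of finite index put $V=[G:\Gamma]$. We write $t_j$, $b_j$ and $\reg_j$ for the order of the torsion, the Betti number and the regulator of $E_\Gamma$ in degree $j$.

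\begin{theorem}\label{r.conseq}
Suppose $C$ has small contractions through degree $k$, and $0\le j\le k$.

(a) If $\lim_\Gamma\dim H_j(\Gamma;W/\ell W)/V=0$ for every prime $\ell$, then $\lim_\Gamma(\ln t_j)/V=0$.

(b) One has $\lim_\Gamma\ln\detp(\partial_{j+1,\Gamma})/V=\ln\det_G(\partial_{j+1})$.

(c) One has $\lim_\Gamma(\ln\reg_j)/V=0$. If $\lim_\Gamma b_{k+1}/V=0$, then also $\limsup_\Gamma(\ln\reg_{k+1})/V\le0$.
\end{theorem}

\begin{proof}
Fix $\ve>0$. Tensoring an operator of propagation at most $D$ with the identity of $W$ preserves integrality, and multiplies $|\cdot|$ by at most $e^{O(D)}$. Take a $(k,\ve')$-contraction with $\ve'$ small, tensor it with $W$, and multiply by $N$. We obtain numbers $B\ge\max(2,N)$ and $r$ with $r\ln B\le\ve$, such that the following holds for every $\Gamma\le H$. There are integer maps $s$ of degree one on $E_\Gamma$, defined in degrees $\le k$, for which
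$$f=N-\partial s-s\partial\quad\text{has rank at most } rV,$$
and $s,f,\partial$ have norm at most $B$ in the relevant degrees. The numbers $N,B,r$ do not depend on $\Gamma$. Since $f$ acts on homology as $N$, we have $b_j\le rV$.

Write $A=\partial_{j+1,\Gamma}$ and $p=N-sA$. Then
\begin{equation}\label{eq.Q}
Q:=fA=Ap,\qquad\|p\|\le2B^2,\qquad\|Q\|\le B^2,\qquad\detp Q\le B^{2rV}\le e^{2\ve V}.
\end{equation}

(a) The torsion subgroup is $T=\overline{\im A}/\im A$. The subgroup $NT$ is a quotient of $f(\overline{\im A})/f(\im A)$, which is contained in $\overline{\im Q}/\im Q$. Hence $|NT|\le e^{2\ve V}$. On the other hand,
$$\ln|T/NT|\le\ln N\cdot\max_{\ell\mid N}\dim H_j(\Gamma;W/\ell W)=o(V).$$
Thus $\limsup_\Gamma(\ln t_j)/V\le2\ve$.

(b) Let $\mu_\Gamma$ be the counting measure of the singular values of $A$, divided by $V$. Each even moment of $\mu_\Gamma$ is eventually equal to that of the spectral measure $\mu$ of $|\partial_{j+1}|$. So $\mu_\Gamma\to\mu$ weakly. If $0<\eta<1$ is not an atom of $\mu$, then
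\begin{equation}\label{eq.weak}
\int_{[\eta,\infty)}\ln x\,d\mu_\Gamma\longrightarrow\int_{[\eta,\infty)}\ln x\,d\mu .
\end{equation}
As $\eta\to0$ the right side decreases to $\ln\det_G(\partial_{j+1})$. This gives L\"uck's inequality
\begin{equation}\label{eq.usc}
\limsup_\Gamma\ \ln\detp(\partial_{j+1,\Gamma})/V\le\ln{\det}_G(\partial_{j+1}),
\end{equation}
which holds in every degree, with or without contractions.

For the opposite inequality we must bound the contribution of the singular values in $(0,\eta)$. Since $\detp A\ge1$ and $\|A\|$ is bounded, their number $\nu$ is $O(V/|\ln\eta|)$. Let $A^+,Q^+$ be the Moore--Penrose inverses. If $x$ is in the real image of $A$, then $fx$ is in the real image of $Q$, and
$$Nx=Asx+fx=Asx+QQ^+fx=A(s+pQ^+f)x.$$
So on this image $NA^+$ is $s+pQ^+f$ followed by an orthogonal projection. List singular values $\sigma_i$ in decreasing order. Weyl's inequality gives $\sigma_i(A^+)\le3B^3\max(1,\sigma_i(Q^+))$. Moreover
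$$\prod_i\max(1,\sigma_i(Q^+))=\frac{\prod_i\max(1,\sigma_i(Q))}{\detp Q}\le B^{2rV}\le e^{2\ve V}.$$
Therefore $\sum_{i\le\nu}\ln\sigma_i(A^+)\le\nu\ln(3B^3)+2\ve V$. Combine this with \eqref{eq.weak}, and let first $\eta\to0$ and then $\ve\to0$.

(c) By \eqref{eq.Q}, $p$ sends $\ker Q$ into the $(j+1)$-cycles. Every such cycle lies in $\ker Q$, and $p$ multiplies it by $N$. Lemma \ref{r.lattice}, applied to $p$ followed by the harmonic projection, gives
$$\reg_{j+1}\le(2B^2)^{b_{j+1}}e^{2\ve V}.$$
Similarly $f^T$ sends $\ker Q^T$ into the $j$-cocycles. Every $j$-cocycle lies in $\ker Q^T$, and $f^T$ multiplies its class by $N$. Hence $1/\reg_j\le B^{b_j}e^{2\ve V}$. Since $\reg_0\le1$, and $b_i\ln B\le\ve V$ for $i\le k$, both assertions follow.
\end{proof}

\section{Construction of small contractions}\label{sec:construct}

\subsection{RFRS systems}\label{sec:rfrs}
Let $G$ be an infinite finitely generated group. An \emph{RFRS system} on $G$ is a chain $G=G_0\ge G_1\ge\cdots$ of finite index normal subgroups with trivial intersection, together with subgroups $K_i\trianglelefteq G_i$ such that
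$$K_{i+1}\le K_i\le G_{i+1},\qquad\Lambda_i:=G_i/K_i\ \text{ is free abelian}.$$
A \emph{character of level $i$} is an epimorphism $G_i\to\BZ$ which vanishes on $K_i$. A group is RFRS exactly when it has such a system, and one may then take $K_i=\ker(G_i\to H_1(G_i,\BQ))$. It will be important to allow larger $K_i$, and so fewer characters.

We recall some standard facts about RFRS groups, see \cite{Kielak} and \cite[Chapter 10]{Luck:book}. For each $H\le G$, the division closure $\cD_H$ of $\BQ[H]$ in the algebra of affiliated operators is a division ring, and $b_j^{(2)}(H)=\dim_{\cD_H}H_j(H;\cD_H)$. If $K\trianglelefteq H$, then $\cD_K$ and $H$ generate a crossed product $\cD_K*(H/K)$. This equals $\cD_H$ if $H/K$ is finite. If $H/K$ is free abelian of finite rank, it is an Ore domain with field of fractions $\cD_H$. In particular, for an epimorphism $\varphi:H\to\BZ$,
\begin{equation}\label{eq.kernel}
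b_j^{(2)}(\ker\varphi)=0\iff H_j(H;\cD_{\ker\varphi}*\BZ)=0 .
\end{equation}

\subsection{Novikov expansions}
Let $C$ be as in Section \ref{sec:small}. For a character $\varphi:G_i\to\BZ$, fix an integer function $h$ on the cells with $h(gc)=\varphi(g)+h(c)$ for $g\in G_i$. We call it the \emph{$\varphi$-height}. A \emph{contraction through degree $k$} of a complex is a map $\tau$ of degree one, defined in degrees $\le k$, with $\partial\tau+\tau\partial=1$ in these degrees. A non-negative complex of free modules has one as soon as its homology vanishes in degrees $\le k$.

\begin{proposition}\label{r.Novikov}
Suppose $G$ has an RFRS system and $\tau$ is a contraction of $\cD_G\ot_{\BZ[G]}C$ through degree $k$. Then there are a character $\varphi$ of some level $s$ and a $G_s$-equivariant linear map $\hat\tau$, sending cells of dimension $\le k$ to formal rational combinations of cells, such that

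(i) each $\hat\tau(c)$ has finitely many terms below any given $\varphi$-height, and $\partial\hat\tau+\hat\tau\partial=1$;

(ii) if $\psi$ is a character of level $0$ and the entries of $\tau$ lie in $\cD_{\ker\psi}*\BZ$, then $\hat\tau$ changes $\psi$-heights by a bounded amount.
\end{proposition}

When all characters are allowed, part (i) is due to Kielak \cite{Kielak}; see also \cite{Fisher,OS2}. We need $\varphi$ to belong to the given system, so we include a proof in Appendix \ref{sec:app}.

\subsection{Two families of walls}

\begin{theorem}\label{r.construct}
Suppose $G$ has an RFRS system. Assume that $b_j^{(2)}(G)=0$ and $b_j^{(2)}(\ker\varphi)=0$ for all $j\le k$ and all characters $\varphi$ of the system. Then every resolution $C$ as above has small contractions through degree $k$.
\end{theorem}

We will push chains upward with respect to one character, as in \cite{BR}, until they reach a wall. Inside the wall a second contraction, cut off along walls for a second character, disposes of most of them. Only the cells near both kinds of wall remain. Truncating Novikov series along walls is also the idea of \cite[Lemma 3.3]{Chen}.

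\begin{proof}
All identities below are in degrees $\le k$.

\emph{Step 1: the two characters.} Apply Proposition \ref{r.Novikov} to a contraction over $\cD_G$. We get a character $\varphi:H_0\to\BZ$, where $H_0=G_s$, and an expansion $\hat\sigma$. The word \emph{height} will refer to $\varphi$. By \eqref{eq.kernel} there is a contraction $\tau$ over $\cD_{\ker\varphi}*\BZ$. Apply the proposition to $\tau$ and the group $H_0$, with the tail of the system. We get a character $\varphi':H_1\to\BZ$, with $H_1\le H_0$, and an expansion $\hat\tau$ which changes heights by a bounded amount.

Fix $a\ge1$ such that $\partial$ and $\hat\tau$ change heights by at most $a$. Let $\sigma$ be obtained from $\hat\sigma$ by discarding the terms which raise the height by more than $3a$. Then $\sigma$ is an $H_0$-operator. The chain map
$$\theta=1-\partial\sigma-\sigma\partial=\partial(\hat\sigma-\sigma)+(\hat\sigma-\sigma)\partial$$
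raises heights by at least $2a+1$, and by at most some $b$. Put $w=b+2a$.

We will choose a large integer $L'$ and then a much larger prime $L$. The letter $A$ denotes constants depending on neither, and $A(L')$ denotes constants not depending on $L$.

\emph{Step 2: walls for $\varphi'$.} Let $\pi_\nu$ be the projection onto the cells with $\varphi'$-height in $[\nu L',(\nu+1)L')$. Put
$$\tau'=\sum_{\nu\in\BZ}\pi_\nu\hat\tau\pi_\nu,\qquad\omega=1-\partial\tau'-\tau'\partial .$$
By Proposition \ref{r.Novikov}(i) these are $H_2$-operators, where $H_2=\varphi'^{-1}(L'\BZ)$. They change heights by at most $a$ and $2a$ respectively.

Suppose $\partial$ changes $\varphi'$-heights by at most $a'$. Let $P'$ be the projection onto the cells of dimension $\le k$ whose $\varphi'$-height is within $a'$ of $L'\BZ$. These cells have density at most $A/L'$. We have $\pi_\nu\partial(1-P')=\partial\pi_\nu(1-P')$ and $(1-P')\partial\pi_\nu=(1-P')\pi_\nu\partial$. Together with $\partial\hat\tau+\hat\tau\partial=1$ this gives $(1-P')\omega(1-P')=0$, that is,
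\begin{equation}\label{eq.omega}
\omega=P'\omega+(1-P')\omega P'.
\end{equation}

\emph{Step 3: walls for $\varphi$.} Let $L$ be a prime larger than $[H_0:H_2]$ and $10w$, and put $H=H_2\cap\varphi^{-1}(L\BZ)$. Let $\chi_r$ be the projection onto the cells whose height is within $r$ of $L\BZ$. Put $P=P'\chi_{w+2a}$, and let $\cP$ be the corresponding set of cells. Since $\varphi$ maps $H_2$ onto $\BZ/L$, each $H_2$-orbit of cells splits into $L$ orbits of $H$, one for each residue of the height. Hence
\begin{equation}\label{eq.dens}
\dens(\cP)\le A/(LL').
\end{equation}

The chain map $\kappa=1-\partial\tau'\chi_{w+a}-\tau'\chi_{w+a}\partial$ changes heights by at most $2a$. It satisfies
$$\kappa\chi_w=\omega\chi_w,\qquad\kappa(1-\chi_{w+2a})=1-\chi_{w+2a}.$$
Therefore $\Theta=\theta\kappa$ raises heights by at least $1$ and at most $w$. Moreover
$$\Theta=1-\partial\Sigma-\Sigma\partial,\qquad\text{where }\Sigma=\tau'\chi_{w+a}+\sigma\kappa .$$
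The norms, denominators and propagations of $\Theta$ and $\Sigma$ are at most $A(L')$.

Split $\Theta=\Theta_1+\Theta_2$, with $\Theta_1=\Theta(1-\chi_w)$ and $\Theta_2=\Theta\chi_w=\theta\omega\chi_w$. By \eqref{eq.omega},
\begin{equation}\label{eq.Theta2}
\Theta_2=\theta\,P\,\omega\chi_w+\theta(1-P')\omega\,P\,\chi_w .
\end{equation}

\emph{Step 4: inverting $1-\Theta_1$.} Write $\Theta_1=\Theta'+\Theta''$, where
$$\Theta'=\theta(1-\chi_{w+2a}),\qquad\Theta''=\Theta(\chi_{w+2a}-\chi_w).$$
A non-zero matrix entry of a word in $\Theta'$ and $\Theta''$ requires a sequence of cells whose heights increase in steps between $1$ and $w$. All these cells but the last have height more than $w$ away from $L\BZ$. They therefore have distinct heights in a single interval $(\nu L+w,(\nu+1)L-w)$. So a non-zero word has length less than $L$, and contains $\Theta''$ at most $4a$ times.

It follows that $u=(1-\Theta_1)^{-1}=\sum_{l<L}\Theta_1^l$ is a sum of fewer than $2^L$ such words. If $N_1\theta$ and $N_2\Theta$ are integral, then so is $N_1^LN_2^{4a}u$. The operator $\theta$ depends on neither $L$ nor $L'$. Hence the propagation of $u$, and the logarithms of its norm and denominator, are at most $AL+A(L')$.

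\emph{Step 5: the contraction.} Put $S=\Sigma u$. Since $\Theta$ commutes with $\partial$,
$$u\partial-\partial u=u(\Theta_1\partial-\partial\Theta_1)u=u(\partial\Theta_2-\Theta_2\partial)u .$$
Also $\partial S+S\partial=(1-\Theta)u+\Sigma(u\partial-\partial u)$ and $(1-\Theta)u=1-\Theta_2u$. Thus
$$F=1-\partial S-S\partial=\Theta_2u-\Sigma u\,\partial\,\Theta_2u+\Sigma u\,\Theta_2\,\partial u .$$
Substituting \eqref{eq.Theta2} writes $F$ as a sum of six terms $UPU'$. Conditions (i) and (ii) of Definition \ref{def.small} hold with $D=AL+A(L')$. By \eqref{eq.dens},
$$D\cdot\dens(\cP)\le\frac A{L'}+\frac{A(L')}{L}.$$
This is less than $\ve$ if we choose first $L'$ and then $L$ large.
\end{proof}

\section{Special cube complexes}\label{sec:cube}

A compact cube complex is called \emph{special} here if it admits a local isometry to the Salvetti complex of a right-angled Artin group \cite{HW1}. Its hyperplanes are then embedded, two-sided and $\pi_1$-injective, and its finite coverings are special.

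\subsection{The hyperplane system}
Let $X$ be a connected compact special cube complex with infinite fundamental group $G$. A \emph{hyperplane cocycle} is an integer $1$-cochain which is constant on each parallelism class of oriented edges. These cocycles are spanned by those dual to single hyperplanes.

Put $G_0=G$, and let $X_i$ be the covering corresponding to $G_i$. Define $K_i$ and $G_{i+1}$ to be the sets of elements of $G_i$ on which all hyperplane cocycles of $X_i$ are respectively zero and even. The next lemma is a variant of Agol's theorem that right-angled Artin groups are virtually RFRS \cite{Agol}.

\begin{lemma}
The subgroups $G_i$ and $K_i$ form an RFRS system.
\end{lemma}
\begin{proof}
The deck group of $X_i\to X$ permutes the hyperplanes, so each $G_i$ is normal. Hyperplane cocycles lift to hyperplane cocycles, so $K_{i+1}\le K_i$. It remains to show that $\bigcap G_i=1$.

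Consider a map of special cube complexes which on each cube is a coordinate projection followed by an isometry onto a cube. Such a map and its lifts pull back hyperplane cocycles to hyperplane cocycles. By induction it sends $G_i$ into the $i$-th subgroup of the target. This applies to the local isometry into a Salvetti complex, which is $\pi_1$-injective. So we may assume that $X$ is a Salvetti complex. It also applies to the retractions of $G$ obtained by killing generators.

Let $G_\infty=\bigcap G_i$, fix a generator $x$, and let $G^x$ be the subgroup generated by the other generators. By induction on their number, and using the retraction onto $G^x$, we have $G_\infty\cap G^x=1$. Suppose $G_\infty\neq1$. Among all words representing non-trivial elements of $G_\infty$, choose one with the fewest letters $x^{\pm1}$. It has at least one such letter.

This word defines a loop in $X_i$ which crosses each hyperplane an even number of times. So two of its letters $x^{\pm1}$ are dual to the same hyperplane of $X_i$. One pair works for infinitely many $i$, and hence for all $i$. Write the word as $w_1x^\epsilon w_2x^{\epsilon'}w_3$, displaying this pair. Put $v=w_2$ if $\epsilon'=-\epsilon$, and $v=x^\epsilon w_2$ otherwise. Let $Z$ be generated by the generators other than $x$ which commute with $x$. That the two letters are dual to the same hyperplane means that $v\in G_iZ$.

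Let $r:G\to Z$ be the retraction. Since $r(G_i)\le G_i$, we get $v\,r(v)^{-1}\in G_i$ for all $i$. This element is represented with fewer letters $x^{\pm1}$ than the chosen word, so it is trivial. Thus $v\in Z$. But then the chosen word can be replaced by $w_1vw_3$ or $w_1vx^\epsilon w_3$, with $v$ written in the generators of $Z$. This contradicts minimality.
\end{proof}

\subsection{Kernels of characters}

\begin{proposition}\label{r.cube}
Suppose the $L^2$-Betti numbers of $X$, and of all hyperplanes of $X$, vanish in degrees $\le k$. Then $b_j^{(2)}(\ker\varphi)=0$ for all $j\le k$ and all characters $\varphi$ of the hyperplane system.
\end{proposition}

\begin{proof}
The hypothesis passes to finite coverings, so we may assume that $\varphi$ has level $0$.

\emph{A single hyperplane.} Let $\psi\ne0$ be the class dual to a hyperplane $Y$. It is an epimorphism, since $Y$ does not separate. Let $X'$ be the complement of an open product neighborhood of $Y$. With coefficients in $R_\psi=\cD_{\ker\psi}*\BZ$ there is an exact sequence
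$$H_j(Y;R_\psi)\to H_j(X';R_\psi)\to H_j(X;R_\psi)\to H_{j-1}(Y;R_\psi).$$
Both $\pi_1(Y)$ and $\pi_1(X')$ map into $\ker\psi$. So the homology of $Y$ and of $X'$ is induced from vector spaces over $\cD_{\ker\psi}$, and is free over $R_\psi$. For $j\le k$ the outer terms vanish by hypothesis. Thus $H_j(X;R_\psi)$ is free. It is also a torsion module, because $b_j^{(2)}(X)=0$. Hence it is zero.

\emph{A general character.} We use a dimension count for modules over crossed products, in the spirit of Brookes and Groves \cite{BG}. Choose hyperplane classes $\psi_1,\dots,\psi_d$ forming a basis of $\Hom(\Lambda_0,\BQ)$. They identify $\Lambda_0$ with a finite index subgroup of $\BZ^d$. Let $R=\cD_{K_0}*\Lambda_0$, with monomials $t^\lambda$ for $\lambda\in\Lambda_0$.

For a character $\psi$ of level $0$, let $R^\psi\subset R$ be spanned by the monomials with $\psi(\lambda)=0$. The ring $R_\psi$ is the Ore localization of $R$ at $R^\psi\setminus\{0\}$. So $H_j(X;R_\psi)=0$ if and only if each element of $H_j(X;R)$ is killed by a non-zero element of $R^\psi$.

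Let $j\le k$ and $y\in H_j(X;R)$. For each $i$ there is a non-zero $a_i\in R^{\psi_i}$ with $a_iy=0$. After multiplying by a monomial of $R^{\psi_i}$, we may assume that the exponents of $a_i$ lie in $\BN^d$. Order $\BN^d$ by total degree and then lexicographically. Let $\mu_i$ be the largest exponent of $a_i$. Its $i$-th coordinate is $0$.

Let $Y_l$ be the $\cD_{K_0}$-span of the elements $t^\lambda y$, where $\lambda\in\Lambda_0\cap\BN^d$ has total degree at most $l$. If $\lambda-\mu_i\in\BN^d$, then the relation $t^{\lambda-\mu_i}a_iy=0$ expresses $t^\lambda y$ through smaller exponents. So $Y_l$ is spanned by the $t^\lambda y$ with $\lambda-\mu_i\notin\BN^d$ for all $i$. For such $\lambda$ and each $i$, some coordinate other than the $i$-th is bounded by a constant. Hence at least two coordinates are bounded, and $\dim Y_l=O(l^{d-2})$.

Suppose no non-zero element of $R^\varphi$ kills $y$. Then the elements $t^\lambda y$ with $\varphi(\lambda)=0$ and $\|\lambda\|_\infty\le l$ are linearly independent. Their number is at least a positive multiple of $l^{d-1}$. Multiplication by a suitable monomial preserves independence and moves them into $Y_{O(l)}$. This is a contradiction for large $l$. Now apply \eqref{eq.kernel}.
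\end{proof}

\begin{corollary}\label{r.seed}
For each $n\ge2$ there is a torsion-free cocompact lattice $\Delta<\mathrm{Isom}^+(\BH^n)$ whose resolutions have small contractions through degree $k$ whenever $2k+1<n$.
\end{corollary}
\begin{proof}
Take a cocompact arithmetic lattice of simplest type. By \cite{BHW,HW2}, it preserves a locally finite family of geodesic hyperplanes with cocompact stabilizers, it acts properly and cocompactly on the dual cube complex, and a torsion-free finite index subgroup $\Delta$ has special quotient $X$. The hyperplanes of $X$ have the fundamental groups of closed hyperbolic $(n-1)$-manifolds. Since $2k<n-1$, Dodziuk's theorem gives the hypothesis of Proposition \ref{r.cube}. Apply Theorem \ref{r.construct} to the hyperplane system.
\end{proof}

\section{Proofs of main results}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm.3}}
We place a contraction for the lattice $\Delta$ at a random position in $\BH^n$, as in Gaboriau's proportionality principle \cite{Gab}. Fix $j$ with $2j+1<n$, and put $K=\ker\varphi$ and $J=\mathrm{Isom}^+(\BH^n)$. Let $C$ and $C^\Delta$ be the chain complexes of triangulations of $\BH^n$ lifted from $M$ and from $\Delta\backslash\BH^n$. For $x\in J$, the translated complex $xC^\Delta$ depends only on $x\Delta$.

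There are chain maps $\alpha_x:C\to xC^\Delta$ and $\beta_x:xC^\Delta\to C$, and homotopies $\gamma_x$, with
$$1-\beta_x\alpha_x=\partial\gamma_x+\gamma_x\partial .$$
They can be chosen to depend on $x\Delta$ in a Borel and $\Pi$-equivariant way, with uniformly bounded coefficients, and to move simplices a uniformly bounded distance. Indeed, consider a pair consisting of a coset $x\Delta$ and a simplex of $C$ or $xC^\Delta$. Modulo $\Pi$, it is represented by $x$ in a fixed relatively compact set and a simplex $c$ or $xc$, with $c$ in a fixed finite list. Construct the maps by induction on dimension. At each step only finitely many cycles have to be filled, and they bound because $\BH^n$ is contractible.

Choose a Lipschitz function $h:\BH^n\to\BR$ with $h(gy)=\varphi(g)+h(y)$ for $g\in\Pi$. For an integer $l\geq1$ let $Y_l$ be the union of the simplices of $C$ meeting $\{|h|\le l\}$. It is $K$-cocompact. By \cite[Theorem 6.13]{Luck:book}, it suffices to show for each $l$ that the image of the $j$-th $L^2$-homology of $Y_l$ in that of $Y_{l'}$ has arbitrarily small $K$-dimension when $l'$ is large.

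Take a $(j,\ve)$-contraction of $C^\Delta$, with data $H,\cP,D,S$, and write $F=\sum_{\nu=1}^6U_\nu PU'_\nu$ in degree $j$. Give $J/H$ its invariant probability measure. For $xH\in J/H$ we translate all these operators to $xC^\Delta$, keeping their names. For an $\ell^2$-cycle $z$ of degree $j$ in $Y_l$ put
$$T_xz=(PU'_\nu\alpha_xz)_{\nu=1}^6 .$$
If $T_xz=0$, then $\alpha_xz=\partial S\alpha_xz$, and so $z=\partial(\beta_xS\alpha_xz+\gamma_xz)$. Thus $z$ bounds an $\ell^2$-chain in $Y_{l'}$, where $l'$ does not depend on $x$.

Let $\cK$ be the space of $\ell^2$-cycles of degree $j$ in $Y_l$ which are orthogonal to all those that bound $\ell^2$-chains in $Y_{l'}$. We have to estimate $\dim_K\cK$. The bounded operators $T_x$ are injective on $\cK$, and they form a measurable $K$-equivariant family. Each component of $T_xz$ is supported on simplices of $x\cP$ with barycenter in
$$\Omega=\{|h|\le l+AD\},$$
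where $A$ does not depend on the contraction. Polar decomposition turns the $T_x$ into an equivariant family of isometric embeddings of $\cK$. Comparing traces over $L^\infty(J/H)\rtimes K$, we see that $\dim_K\cK$ is at most six times the expected number of barycenters of $x\cP$ in a fundamental domain for $K$ in $\Omega$.

The random set of barycenters is $J$-invariant, with $\dens(\cP)/\vol(\Delta\backslash\BH^n)$ points per unit volume. The fundamental domain has volume $O(l+D)$. Hence
$$\dim_K\cK=O\big((l+D)\dens(\cP)\big)=O\big((l+1)\ve\big),$$
with constants independent of $\ve$. This proves Theorem \ref{thm.3}.\qed

\subsection{Proof of Theorem \ref{thm.2}}
Both sides of each assertion are multiplicative under finite coverings, so we may assume that $\Pi$ is RFRS. Let $k$ be the largest integer with $2k+1<n$. Choose any RFRS system on $\Pi$. Its characters are defined on fundamental groups of closed hyperbolic $n$-manifolds. By Theorem \ref{thm.3} and Dodziuk's theorem, the hypotheses of Theorem \ref{r.construct} hold. So all resolutions have small contractions through degree $k$.

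We apply this to two resolutions. The first is $C=C_*(\tilde M)$. The second is the complex $C'_j=C_c^{n-j}(\tilde M)$ of finitely supported cochains, which is a free resolution of $\BZ$ by Poincar\'e duality. Put $E'=C'\ot W^*$, where $W^*$ is the dual module with the dual basis. Then $E'_\Gamma$ is the transpose of $E_\Gamma$. Marking its invariants with a prime, we have
$$\partial'_{j,\Gamma}=\partial_{n+1-j,\Gamma}^T,\qquad t'_j=t_{n-1-j},\qquad\reg'_j=1/\reg_{n-j}.$$
The hypothesis of Theorem \ref{r.conseq}(a) holds for $W$ and $W^*$ by \eqref{eq.Chen}. Applying Theorem \ref{r.conseq} to $E$ and $E'$ gives parts (a), (c) and (d).

For (b), let $n=2m+1$, so that $k=m-1$. Put $V=[\Pi:\Gamma]$ and
$$d_j=\ln\detp\partial_{j,\Gamma},\qquad z_j=\ln\vol(\ker\partial_{j,\Gamma}),\qquad y_j=\ln\vol(\overline{\im\partial_{j+1,\Gamma}}).$$
Then $z_0=0$ and $\ln\reg_j=z_j-y_j$. By \eqref{eq.det},
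\begin{equation}\label{eq.dzy}
d_{j+1}=\ln t_j+z_{j+1}+y_j .
\end{equation}
For $j<m$, parts (a) and (d) turn this into $z_{j+1}=d_{j+1}-z_j+o(V)$. By \eqref{eq.Chen} with $\BF=\BQ$ we have $b_m=o(V)$. So Theorem \ref{r.conseq}(c) gives
$$y_m\ge z_m-o(V)=\sum_{j=1}^m(-1)^{m-j}d_j-o(V).$$
The same argument applies to $E'$. There $d'_j=d_{n+1-j}$, and $y'_m=z_{m+1}$ by Section \ref{sec:lattice}. Hence
$$z_{m+1}\ge\sum_{j=1}^m(-1)^{m-j}d_{n+1-j}-o(V).$$
Inserting both bounds in \eqref{eq.dzy} with $j=m$, we obtain
$$\ln t_m\le\sum_{j=1}^n(-1)^{m+1-j}d_j+o(V).$$
For $j\neq m+1$, the ratio $d_j/V$ converges to $\ln\det_\Pi(\partial_j)$ by (c). The remaining term has a positive sign, and \eqref{eq.usc} applies to it. Thus $\limsup_\Gamma(\ln t_m)/V\le(-1)^m\rho^{(2)}(M;W)$. This completes the proof of Theorem \ref{thm.2}, and so of Theorem \ref{thm.1}.\qed

\begin{remark}\label{rem.low}
Suppose $n\le5$ and $W=\BZ$. Then \eqref{eq.Chen} is needed over finite fields only in degree $0$, where it is trivial, and in degree $1$ when $n\geq4$. In that case a finite index subgroup of $\Pi$ maps onto $\BZ$ with finitely generated kernel \cite{Kielak}, so the number of generators of $\Gamma$ is $o(V)$. The estimate $b_m=o(V)$ follows from L\"uck's approximation theorem.
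\end{remark}

\appendix
\section{Proof of Proposition \ref{r.Novikov}}\label{sec:app}

The use of lexicographic orders and Malcev--Neumann series for this purpose comes from \cite{Kielak,OS2}.

\subsection{Expansions}
Let $\alpha_i:G_i\to\Lambda_i$ be the projection. Inclusion induces a map $\Lambda_{i+1}\to\Lambda_i$. Choose inductively translation invariant total orders on the $\Lambda_i$, so that an element of $\Lambda_{i+1}$ is positive whenever its image in $\Lambda_i$ is. The Malcev--Neumann ring $\cD_{K_i}((\Lambda_i))$ of series with well-ordered support is a division ring. It contains $\cD_{K_i}*\Lambda_i$, and hence $\cD_{G_i}$. So each $x\in\cD_{G_i}$ has an \emph{$i$-expansion} $\sum_\lambda x_\lambda$, whose term $x_\lambda$ of degree $\lambda$ lies in $\cD_{K_i}g$ for any $g\in\alpha_i^{-1}(\lambda)$. If $x\in\cD_H$ with $H\le G_i$, then the expansion lies in the division subring $\cD_{H\cap K_i}((\alpha_iH))$.

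For $s\ge i$ let $\pr_s:\cD_{G_i}\to\cD_{G_s}$ be the projection onto the identity component of the crossed product. Expansions at different levels are compatible:

\smallskip
$(*)$ \emph{The $s$-expansion of $\pr_s(x_\lambda)$ consists of those terms of the $s$-expansion of $\pr_s(x)$ whose degrees map to $\lambda$.}
\smallskip

Decomposing $x$ over the cosets of $G_s$ reduces this to the case $x\in\cD_{G_s}$. Expand first at level $i$, and then expand each term at level $s$. By the choice of orders, this defines a ring homomorphism $\cD_{G_s}\to\cD_{K_s}((\Lambda_s))$. It agrees with the $s$-expansion on $\BQ[G_s]$, hence on the division ring which $\BQ[G_s]$ generates.

\subsection{Grids}
Call $g\in G_s$ \emph{positive} if $\alpha_s(g)>0$. Conjugation in $G_s$ preserves positivity. Write $Y^*$ for the monoid generated by a set $Y$. A \emph{grid} in $G_s$ is a subset of some $FY^*$, where $F,Y\subset G_s$ are finite and all elements of $Y$ are positive.

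\begin{lemma}\label{r.grid}
(a) Finite unions and products of grids are grids.

(b) If all elements of a grid $T$ are positive, then $T^*$ is a grid.

(c) If $T$ is a grid in $G_s$, then $T\cap G_{s+1}$ is a grid in $G_{s+1}$.

(d) If $T$ is a grid in $G_s$ and $\Lambda_s\ne0$, there is a character $\varphi$ of level $s$ such that $T\cap\{\varphi\le c\}$ is finite for all $c$.
\end{lemma}
\begin{proof}
For (a), enlarge $Y$ by finitely many conjugates. For the rest let $T\subset FY^*$.

(b) For $f\in F$, the set of $(n_y)\in\BN^Y$ with $\alpha_s(f)+\sum n_y\alpha_s(y)>0$ is upward closed. It has finitely many minimal elements, by Dickson's lemma. So there is $q$ with the following property: if $v$ is a word in $Y$ and $fv$ is positive, then $v$ has a subsequence $v'$ of length at most $q$ with $fv'$ positive. Move the letters of $v'$ to the left. This writes $fv$ as $fv'$ times a product of conjugates of elements of $Y$ by words of length at most $q$. Hence $T\subset Y_1^*$ for a finite set $Y_1$ of positive elements.

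(c) Let $q=[G_s:G_{s+1}]$. A word in $Y$ of length at least $q$ has the form $v_1vv_2$, where $v_1v$ has length at most $q$, and $v$ is non-empty and represents an element of $G_{s+1}$. Then
$$fv_1vv_2=(fv_1)v(fv_1)^{-1}\cdot fv_1v_2 .$$
Repeating this gives $T\subset Y_1^*F_1$, with $F_1$ finite and $Y_1\subset G_{s+1}$ a finite set of positive elements. These remain positive at level $s+1$. Now $T\cap G_{s+1}\subset Y_1^*(F_1\cap G_{s+1})$, and (a) applies.

(d) We may assume $Y\neq\emptyset$. The rational convex hull of $\alpha_s(Y)$ does not contain $0$. So some character of level $s$ is positive on $Y$.
\end{proof}

Let $R_s$ be the set of $x\in\cD_{G_s}$ whose $s$-expansion has all its terms in $\BQ[G_s]$, and is supported on a grid. By Lemma \ref{r.grid}, $R_s$ is a ring, and $1-y$ is a unit of $R_s$ whenever $y\in R_s$ has positive support. By $(*)$ and Lemma \ref{r.grid}(c), we have $\pr_{s+1}(R_s)\subset R_{s+1}$.

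\subsection{Inversion}
For $i\le s$ put
$$\cR_{i,s}=\{x\in\cD_{G_i}:\ \pr_s(gxg')\in R_s\text{ for all }g,g'\in G_i\}.$$
Choose coset representatives $g_a$ for $G_s$ in $G_i$. Then $x\in\cR_{i,s}$ exactly when the matrix $(\pr_s(g_axg_b^{-1}))$ of multiplication by $x$ has entries in $R_s$. So $\cR_{i,s}$ is a ring containing $\BQ[G_i]$. These rings increase with $s$; let $\cR_i$ be their union. For $i\le i'\le s$ and $z\in\cD_{G_{i'}}$, the definition gives
\begin{equation}\label{eq.conj}
z\in\cR_{i,s}\iff gzg^{-1}\in\cR_{i',s}\ \text{ for all }g\in G_i .
\end{equation}
It suffices to test one $g$ in each coset of $G_{i'}$, so the same equivalence holds for $\cR_i$ and $\cR_{i'}$.

\begin{lemma}\label{r.lead}
Let $x_0$ be the term of least degree in the $i$-expansion of a non-zero $x\in\cR_{i,s}$. Then $x_0\in\cR_{i,s}$. If $x_0^{-1}\in\cR_i$, then $x^{-1}\in\cR_i$.
\end{lemma}
\begin{proof}
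The first assertion follows from $(*)$. For the second, increase $s$ so that $y=1-xx_0^{-1}$ lies in $\cR_{i,s}$. Its $i$-expansion has only terms of positive degree. By $(*)$, every $g$ in the support of the entry $y_{ab}$ of its matrix satisfies
$$\alpha_i(g)>\alpha_i(g_a)-\alpha_i(g_b).$$
In particular $y_{11}$ has positive support, so $1-y_{11}$ is a unit of $R_s$. Eliminating the first row and column replaces $y_{ab}$ by $y_{ab}+y_{a1}(1-y_{11})^{-1}y_{1b}$, which satisfies the same inequality. By induction on the size, the matrix of $1-y$ is invertible over $R_s$. Hence $x^{-1}=x_0^{-1}(1-y)^{-1}\in\cR_i$.
\end{proof}

\begin{lemma}
One has $\cR_0=\cD_G$.
\end{lemma}
\begin{proof}
We first show that each non-zero $x\in\BQ[G_i]$ is invertible in $\cR_i$, for all $i$, by induction on the size of its support. We may assume that the support contains $1$ and some other element. Let $i'$ be the largest index with $x\in\BQ[G_{i'}]$. Each $G_i$-conjugate of $x$ is supported in $G_{i'}$ but not in $G_{i'+1}$, hence not in $K_{i'}$. So its term of least degree at level $i'$ has smaller support. By induction and Lemma \ref{r.lead}, each conjugate is invertible in $\cR_{i'}$. By \eqref{eq.conj}, $x^{-1}\in\cR_i$.

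Now fix $s$. We show by downward induction on $i\le s$ that each non-zero $x\in\cR_{i,s}$ is invertible in $\cR_i$. By Lemma \ref{r.lead} it is enough to invert $x_0$. If $i=s$, then $x_0\in\BQ[G_s]$ and we are done. If $i<s$, write $x_0=zg$ with $g\in G_i$ and $z\in\cD_{K_i}\subset\cD_{G_{i+1}}$. By \eqref{eq.conj}, all $G_i$-conjugates of $z$ lie in $\cR_{i+1,s}$. By induction their inverses lie in $\cR_{i+1}$. So $z^{-1}\in\cR_i$, again by \eqref{eq.conj}.

Thus $\cR_0$ is a division subring of $\cD_G$ containing $\BQ[G]$, and so equals $\cD_G$.
\end{proof}

We can now prove Proposition \ref{r.Novikov}. Choose $s$ so large that the entries of $\tau$ lie in $\cR_{0,s}$. We may also assume $\Lambda_s\ne0$, since otherwise the chain $G_i$ would be eventually constant. View $C$ as a complex of free $\BZ[G_s]$-modules. Then $\tau$ becomes a matrix over $R_s$. Let $\hat\tau$ be given by the $s$-expansions of its entries, and apply Lemma \ref{r.grid}(d) to the union of their supports to obtain $\varphi$. Since expansion is a ring homomorphism, (i) holds. Finally, an element of $\cD_{\ker\psi}*\BZ$ has a $0$-expansion on whose degrees $\psi$ is bounded. By $(*)$, $\psi$ is bounded on the supports of the entries of $\hat\tau$. This is (ii).\qed

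\end{document}
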